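# Optimal Estimation of Co-heritability under Arbitrary Designs

Claude

*Autonomous unpublished manuscript*

**Abstract**

Optimal estimators of co-heritability in high-dimensional linear models rely on sparse effects or on restrictions on linkage disequilibrium (LD). Mixed-model estimators instead rely on a model for the effect sizes. This paper determines the minimax risk for every design, when the effects are sums of independent mean-zero components of unknown size and location. For co-heritability, heritability and every other quadratic functional, the risk equals the value of an explicit convex program up to absolute constants. The solution of the program gives an estimator within a factor 12 of optimal. The same program characterizes the risk for fixed effects in any ellipsoid, and more generally in any ball of bounded type-2 constant. This extends the classical theory of quadratic functionals beyond diagonal problems. For $n$ individuals drawn from an arbitrary unknown population and genotyped at $p\ge n$ markers, the estimator has error of order $\sqrt{p\log p}/n$, with no sparsity assumption and no condition on LD. Conditionally on the genotypes this rate is sharp, including the logarithm.

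## 1 Introduction

### 1.1 Motivation and Background

Co-heritability measures how much genetic basis two traits share. In genome-wide association studies it is usually estimated under a random-effects model in which the variance of each effect is specified up to a few parameters (Bulik-Sullivan et al., 2015). For independent markers, some misspecification of these variances is harmless (Jiang et al., 2016). Under LD it causes bias, because well-tagged causal variants are overcounted (Speed et al., 2012). The variances cannot be specified correctly without knowing which variants are causal.

Guo, Wang, Cai and Li (2016) avoided this difficulty by treating the effects as fixed and $k$-sparse. They assumed that the design covariance has eigenvalues bounded away from zero and infinity. For bounded signals their de-biased estimators attain the rate $n^{-1/2}+k\log p/n$. Wang, Li and Li (2021) developed sparse methods for the LD-weighted genetic covariance. These results do not cover polygenic traits, for which $k$ may exceed $n$.

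Without sparsity, heritability can be estimated at the rate $n^{-1/2}+\sqrt p/n$ if the LD matrix is known (Dicker, 2014; Verzelen and Gassiat, 2018). If it is unknown and the effects are fixed, consistency is possible only slightly beyond $p\asymp n$ (Kong and Valiant, 2018). It is impossible for $p\ge n^{1+\nu}$ with $\nu>0$ (Verzelen and Gassiat, 2018). Several methods therefore use block structure in LD (Hou et al., 2019; Xue and Zhao, 2023). Robustness to both the effects and the design remains an active goal (Wang and Lin, 2026).

Two questions arise. How accurately can co-heritability be estimated from a given genotype matrix when the genetic architecture is unknown? Is accurate estimation possible for polygenic traits when $p\gg n$ and nothing is known about LD?

The first is a question about quadratic functionals. For linear functionals over convex sets, affine estimators are nearly minimax for every design (Donoho, 1994). The corresponding theory for quadratic functionals treats diagonal problems, in which the design, the functional and the parameter space share their axes (Donoho and Nussbaum, 1990; Fan, 1991; Cai and Low, 2005). Juditsky and Nemirovski (2020) constructed quadratic estimators for general designs by convex programming. To our knowledge, no matching lower bound for general designs has been proved.

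### 1.2 Problem Formulation

Two traits follow the linear models

$$y=X\beta+\epsilon,\qquad w=Z\gamma+\delta, \tag{1}$$

where $X\in\mathbb R^{n_1\times p}$ and $Z\in\mathbb R^{n_2\times p}$ contain centered genotypes. Guo et al. (2016) considered

$$\mathrm I=\langle\beta,\gamma\rangle,\qquad \mathrm Q(\beta)=\|\beta\|_2^2,\qquad \mathrm Q(\gamma)=\|\gamma\|_2^2. \tag{2}$$

In a population with LD matrix $\Sigma$, the genetic covariance and variances are

$$\mathrm I_\Sigma=\beta^\top\Sigma\gamma,\qquad \mathrm Q_\Sigma(\beta)=\beta^\top\Sigma\beta,\qquad \mathrm Q_\Sigma(\gamma)=\gamma^\top\Sigma\gamma. \tag{3}$$

These remain meaningful when $\Sigma$ is singular. In either version, the genetic correlation $\mathrm R$ is the first quantity divided by the geometric mean of the other two.

Stacking the samples gives

$$Y=D\theta+\varepsilon,\qquad Y=(y,w),\quad D=\operatorname{diag}(X,Z),\quad\theta=(\beta,\gamma). \tag{4}$$

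Each quantity in (2) and (3) has the form $\tau=\theta^\top T\theta$ with $T$ symmetric. The general results below hold for any matrix $D$ and any symmetric $T$.

Fix a norm $\|\cdot\|$ on the effects. Fix also a compact convex set $\mathcal N$ of noise covariance matrices with $I\in\mathcal N$ and $0\preceq\Psi\preceq I$ for all $\Psi\in\mathcal N$. The class $\mathcal P$ consists of the laws, conditional on $D$, under which

$$\theta=\sum_c\xi_cb_c,\quad\sum_c\|b_c\|^2\le1,\qquad\quad \varepsilon=\sum_c\zeta_ca_c,\quad\sum_ca_ca_c^\top\in\mathcal N. \tag{5}$$

The sums are finite, and the vectors $b_c,a_c$ are nonrandom and unknown. The variables $\xi_c,\zeta_c$ are independent, with mean zero, variance one and fourth moment at most 3. Random signs and standard normal variables qualify. The unit bounds in (5) are a choice of scale.

For genetic studies we take the $\ell_1$ norm and let $\mathcal N$ contain all diagonal matrices with entries in $[0,1]$. We call this the *polygenic class*. It includes the following cases.

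- Choose any $\beta,\gamma$ with $\|\beta\|_2^2+\|\gamma\|_2^2\le1/2$, and multiply each pair $(\beta_j,\gamma_j)$ by an independent random sign. The quantities in (2) do not change. The causal set, the effect sizes and their relation to LD are unrestricted.
- Let each $c$ be an untyped causal variant, and let $b_c$ describe how the typed markers tag it. The marker effects are then correlated in an unknown way.

The minimax risk is

$$\mathcal R=\inf_{\widehat\tau}\ \sup_{\mathcal P}\ \{\mathbb E(\widehat\tau-\theta^\top T\theta)^2\}^{1/2},$$

where the infimum is over all estimators and $D$ is held fixed.

### 1.3 Methods and Main Results

The proposed estimator is a quadratic form in the phenotypes. Its matrix minimizes a convex criterion that depends on the genotypes only. Let $\Delta^*$ be the minimum value. There are three main results.

1. For every design, functional, norm and noise class,
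$$\Delta^*/6\le\mathcal R\le2\Delta^*.$$
Related individuals, different ancestries and perfectly correlated markers are all allowed.
2. For fixed effects with $\|\theta\|\le1$, the minimax risk is again of order $\Delta^*$ when the norm has bounded type-2 constant. This includes every ellipsoid.
3. In the polygenic class with $p\ge n$, the quantities (3) are estimated at the rate $\sqrt{p\log p}/n$ under every distribution of bounded genotypes. This rate is optimal conditionally on the genotypes when $n^{1+\nu}\le p\le n^2/\log n$.

Thus random signs extend consistent estimation under unknown LD from $p\approx n$ to $p\approx n^2$, with no model for the effect sizes.

The main step is the lower bound. It converts an arbitrary estimator into a quadratic one, by averaging its second Hermite coefficient along a path of Gaussian models.

### 1.4 Organization of the Paper

Section 2 constructs the estimators. Section 3 states the upper and lower bounds, and Section 4 proves them.

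### 1.5 Notation and Definitions

For a matrix, $\|\cdot\|_2$, $\|\cdot\|_F$ and $\|\cdot\|_{\max}$ denote the spectral norm, the Frobenius norm and the largest absolute entry. We write $\langle A,B\rangle=\operatorname{tr}(A^\top B)$. The rows and columns of $X$ are $X_{i\cdot}$ and $X_{\cdot j}$, and $e_j$ is a coordinate vector. Constants $c,C>0$ are absolute unless stated otherwise.

Let $\mathcal S$ be the convex hull of $\{bb^\top:\|b\|\le1\}$, a compact set. For $S\in\mathcal S$ and $\Psi\in\mathcal N$, the law with independent $\theta\sim N(0,S)$ and $\varepsilon\sim N(0,\Psi)$ belongs to $\mathcal P$. We call these laws the *Gaussian members* of $\mathcal P$.

The *type-2 constant* of the norm is the smallest $\kappa\ge1$ such that $\mathbb E\|\sum_cg_cb_c\|^2\le\kappa^2\sum_c\|b_c\|^2$ for all finite families $(b_c)$, where the $g_c$ are independent standard normal variables.

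## 2 Estimation Methods

### 2.1 Estimation of a Quadratic Functional

For a symmetric matrix $A$, let $\widehat\tau_A=Y^\top AY-\operatorname{tr}A$. Its error is

$$\widehat\tau_A-\tau=\theta^\top(D^\top AD-T)\theta+2\varepsilon^\top AD\theta+(\varepsilon^\top A\varepsilon-\operatorname{tr}A). \tag{6}$$

We control these terms by the criterion

$$\Delta(A)=\sup_{\|b\|,\|b'\|\le1}b^\top(D^\top AD-T)b'+\sup_{\Psi\in\mathcal N}|\langle A,\Psi-I\rangle|+\sup_{\|b\|\le1}\|ADb\|_2+\|A\|_F. \tag{7}$$

This function is convex and coercive. Let $\widehat A$ be a minimizer, and set $\Delta^*=\Delta(\widehat A)$ and $\widehat\tau=\widehat\tau_{\widehat A}$.

In the polygenic class, (7) becomes

$$\|D^\top AD-T\|_{\max}+\frac12\Big(\sum_i|A_{ii}|+|\operatorname{tr}A|\Big)+\max_j\|AD_{\cdot j}\|_2+\|A\|_F. \tag{8}$$

Minimizing (8) is a second-order cone program of polynomial size. When $p\gg n$, the matrix $D^\top AD$ has too low a rank to approximate a well-conditioned $T$ in spectral norm. Independent components make an entrywise approximation sufficient.

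Remark 1. The construction combines earlier ideas. Rao (1971) minimized the norm of a quadratic estimator subject to exact unbiasedness, and Speed et al. (2012) chose marker weights to equalize tagging. Javanmard and Montanari (2014) and Guo et al. (2016) chose de-biasing directions under entrywise constraints, and showed feasibility using the unknown inverse covariance. We use the same device to bound $\Delta^*$.

### 2.2 Estimation of I, Q and R

Table 1 gives the procedure. It uses no reference panel and no estimate of $\beta$, $\gamma$ or $\Sigma^{-1}$.

Table 1: Estimation of co-heritability, heritability and genetic correlation.

| Step | Operation |
|---|---|
| 1 | Set $T_0=I$ for (2). Set $T_0=\widehat\Sigma=(X^\top X+Z^\top Z)/(n_1+n_2)$ for (3). |
| 2 | Form the three symmetric matrices $T$ that represent $\beta^\top T_0\gamma$, $\beta^\top T_0\beta$ and $\gamma^\top T_0\gamma$. |
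| 3 | For each $T$, minimize (8) and compute $Y^\top\widehat AY-\operatorname{tr}\widehat A$. Call the results $\widehat{\mathrm I}$, $\widehat{\mathrm Q}(\beta)$ and $\widehat{\mathrm Q}(\gamma)$. |
| 4 | Let $\widehat{\mathrm R}$ be $\widehat{\mathrm I}/\{\widehat{\mathrm Q}(\beta)\widehat{\mathrm Q}(\gamma)\}^{1/2}$, truncated to $[-1,1]$. Set $\widehat{\mathrm R}=0$ if either variance estimate is not positive. |

## 3 Theoretical Analysis

### 3.1 Upper Bound Analysis

The first result makes no assumption on the design.

**Theorem 1.** *For every $D$, $T$, norm and class $\mathcal N$, and every symmetric $A$,*

$$\sup_{\mathcal P}\{\mathbb E(\widehat\tau_A-\tau)^2\}^{1/2}\le2\Delta(A).$$

By Markov's inequality, $\widehat\tau\pm2\Delta^*/\sqrt\alpha$ covers $\tau$ with probability at least $1-\alpha$ in finite samples. Its length can be computed before any phenotype is measured.

We next evaluate the risk when individuals are sampled from a population.

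(A1) $n_1=n_2=n\ge2$ and $3\le p\le e^n$. The matrices $X$ and $Z$ are independent. Each has i.i.d. rows and entries in $[-1,1]$. The second-moment matrices of their rows are $\Sigma$ and $\Gamma$.

Boundedness holds automatically for rescaled genotypes. The dependence among markers is arbitrary. For $\lambda>0$, define the effective number of markers

$$p_\lambda=\operatorname{tr}\{\Sigma(\Sigma+\lambda I)^{-1}\}\le p.$$

For an estimator in Step 3 of Table 1, let $r(X,Z)$ be its conditional root mean squared error for the target in (2) or (3), maximized over the polygenic class.

**Theorem 2.** *Assume (A1).*

*(a) If the rows of $X$ and $Z$ have the same distribution, then for each quantity in (3),*

$$\mathbb E\,r(X,Z)\le C\left[\sqrt{\frac{\log p}n}+\min\left\{\frac{\sqrt{p\log p}}n,\ \inf_{\lambda>0}\Big(\lambda+\frac{\sqrt{p_\lambda}\,\log p}n\Big)\right\}\right].$$

*(b) Suppose instead that $\Sigma,\Gamma\succeq I/M_1$ and $p\ge n^{1+\nu}$, for constants $M_1\ge1$ and $\nu>0$. The two populations may differ. Then for each quantity in (2),*

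$$\mathbb E\,r(X,Z)\le C(M_1,\nu)\,\frac{\sqrt{p\log p}}n.$$

Part (a) gives consistency whenever $p\log p=o(n^2)$, even if every marker is causal. The estimator also benefits automatically from strong LD, through $p_\lambda$.

The bounds carry over to the genetic correlation. If the three estimation errors are at most $\eta$ and both genetic variances are at least $\eta_0^2$, then

$$|\widehat{\mathrm R}-\mathrm R|\le4\eta/\eta_0^2. \tag{9}$$

This is trivial for $\eta>\eta_0^2/2$. Otherwise the estimated denominator is within a factor $1\pm\eta/\eta_0^2$ of the true one, and (9) follows from $|\mathrm R|\le1$.

### 3.2 Minimax Lower Bound

The next theorem is the main result. With Theorem 1, it shows that no estimator improves on $\widehat\tau$ by more than a factor 12, for any design.

**Theorem 3.** *For every $D$, $T$, norm and class $\mathcal N$, the supremum of the root mean squared error of any estimator over the Gaussian members of $\mathcal P$ is at least $\Delta^*/6$. Consequently*

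$$\Delta^*/6\le\mathcal R\le2\Delta^*.$$

The same program solves the fixed-effects problem. Let $\mathcal R_{\rm fix}$ be the minimax root mean squared error when $\theta$ is nonrandom with $\|\theta\|\le1$ and $\varepsilon\sim N(0,\Psi)$ with $\Psi\in\mathcal N$. Known noise corresponds to $\mathcal N=\{I\}$.

**Theorem 4.** *If the norm has type-2 constant $\kappa$, then for every $D$, $T$ and $\mathcal N$,*

$$\frac{c\,\Delta^*}{\kappa^2\log(e\kappa)}\le\mathcal R_{\rm fix}\le2\Delta^*.$$

*The estimator $\widehat\tau$ satisfies the upper bound.*

For any ellipsoid, $\kappa=1$. For an $\ell_q$ ball with $2\le q<\infty$, $\kappa\le C\sqrt q$. For a bounded intersection of $J$ centered elliptic cylinders, $\kappa\le C\sqrt{\log(eJ)}$. The last case covers bounds on individual effects and on the heritability of each region. Some geometric condition is necessary, since quadratic estimators can have the wrong rate over $\ell_q$ bodies with $q<2$ (Cai and Low, 2005).

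Remark 2. Duality between estimators and hardest subproblems is central to Donoho (1994) and Polyanskiy and Wu (2019). For estimating the whole vector, Juditsky and Nemirovski (2018) combined duality with Gaussian priors, and Neykov (2025) used type-2 geometry. The proofs of Theorems 3 and 4 draw on these ideas. The additional difficulty here is that $\tau$ may fluctuate under a Gaussian prior by far more than $\Delta^*$. Separating its prior means therefore does not give a lower bound.

The last result shows that the rate in Theorem 2 is sharp, even for independent markers with a known distribution.

**Theorem 5.** *Let $X$ and $Z$ be $n\times p$ with independent random signs as entries, so that $\mathrm I=\mathrm I_\Sigma$. Suppose $n^{1+\nu}\le p\le n^2$ for a fixed $\nu>0$, and consider estimating $\mathrm I$ in the polygenic class.*

*(a) With probability tending to one as $n\to\infty$,*

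$$\mathcal R\ge c(\nu)\min\Big\{1,\frac{\sqrt{p\log p}}n\Big\}.$$

*(b) There are two laws in the class, not depending on the designs, under which the pairs $(\beta_j,\gamma_j)$ are i.i.d. and the following holds. For large $n$, every estimator has error at least $\sqrt p/(8n)$ with probability at least $1/4$ under one of them.*

Remark 3. In part (a), the hardest architecture may depend on the observed genotypes. If it must be fixed in advance, part (b) shows optimality up to a factor $\sqrt{\log p}$, and we do not close this gap. The polygenic class does not exploit sparsity, so sparse methods can be better when $k\ll\sqrt p$. It also excludes genome-wide alignment of effect signs with LD, such as assortative mating produces. The impossibility results in Section 1.1 show that some restriction of this kind is needed.

## 4 Proofs

### 4.1 Proof of Theorem 1

Let $t_1,\dots,t_4$ be the four terms of (7), and put $E=D^\top AD-T$. Let $B$ and $F$ have columns $b_c$ and $a_c$, so that $\Psi=FF^\top\preceq I$. With $u=(\xi,\zeta)$, the error (6) equals $u^\top Mu-\operatorname{tr}A$, where

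$$M=\begin{pmatrix}B^\top EB&B^\top D^\top AF\\F^\top ADB&F^\top AF\end{pmatrix}.$$

Its mean is $\sum_cb_c^\top Eb_c+\langle A,\Psi-I\rangle$, which is at most $t_1+t_2$ in absolute value. By independence and the fourth-moment bound, its variance is

$$2\sum_{i\ne j}M_{ij}^2+\sum_i(\mathbb Eu_i^4-1)M_{ii}^2\le2\|M\|_F^2.$$

Since $\sum_c\|b_c\|^2\le1$ and $\|F\|_2\le1$,

$$\|B^\top EB\|_F^2\le t_1^2\sum_{c,c'}\|b_c\|^2\|b_{c'}\|^2\le t_1^2,\qquad\|F^\top ADB\|_F\le t_3,\qquad\|F^\top AF\|_F\le t_4.$$

The mean squared error is therefore at most $(t_1+t_2)^2+2t_1^2+4t_3^2+2t_4^2\le4\Delta(A)^2$. ∎

### 4.2 Proof of Theorem 2

**Reduction.** For an $n\times n$ matrix $K$, define

$$\mathcal E(K;T_0)=\|X^\top KZ-T_0\|_{\max}+\max_j\|K^\top X_{\cdot j}\|_2+\max_l\|KZ_{\cdot l}\|_2+\|K\|_F.$$

The matrix $A=\frac12\begin{pmatrix}0&K\\K^\top&0\end{pmatrix}$ has zero diagonal. For the target $\beta^\top T_0\gamma$, formula (8) gives $\Delta(A)\le\mathcal E(K;T_0)$.

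For $\beta^\top T_0\beta$, apply the same construction to two disjoint sets of $\lfloor n/2\rfloor$ rows of $X$, and set the other entries of $A$ to zero. The same inequality holds with these two samples in place of $X$ and $Z$. The target $\gamma^\top T_0\gamma$ is handled in the same way.

In part (a), replacing $\widehat\Sigma$ by $\Sigma$ changes (8) by at most $\|\widehat\Sigma-\Sigma\|_{\max}$, for every $A$. Theorem 1, applied to the population target, therefore gives

$$r(X,Z)\le2\,\mathcal E(K;\Sigma)+4\|\widehat\Sigma-\Sigma\|_{\max}$$

for every $K$. By Hoeffding's inequality, the last term has expectation at most $C\sqrt{\log p/n}$. In part (b), $r(X,Z)\le2\mathcal E(K;I)$. It remains to exhibit a good $K$, which may depend on the unknown population.

Let $x$ and $z$ denote generic rows of $X$ and $Z$.

**Lemma 1.** *Assume (A1), and let $\phi,\phi':[-1,1]^p\to\mathbb R^p$ be bounded and measurable. Let $\Phi$ and $\Phi'$ have rows $\phi(X_{i\cdot})$ and $\phi'(Z_{i\cdot})$. Put*

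$$G=\Phi\Phi'^\top,\qquad m_j=\mathbb E\{x_j\phi(x)\},\qquad m_l'=\mathbb E\{z_l\phi'(z)\},\qquad H_{jl}=\langle m_j,m_l'\rangle.$$

*Then*

$$\mathbb E\,\mathcal E(G/n^2;H)\le C\,\mathbb E\left[\frac{\sqrt{\log p}}n\Big(\max_l\|\Phi m_l'\|_2+\max_j\|\Phi'm_j\|_2+\frac{\|G\|_F}n\Big)+\frac{\log p}{n^2}\|G\|_2\right].$$

*Proof.* Put $K=G/n^2$, $\widehat m_j=\Phi^\top X_{\cdot j}/n$ and $\widehat m_l'=\Phi'^\top Z_{\cdot l}/n$. Then

$$(X^\top KZ-H)_{jl}=\langle\widehat m_j-m_j,m_l'\rangle+\langle m_j,\widehat m_l'-m_l'\rangle+\langle\widehat m_j-m_j,\widehat m_l'-m_l'\rangle.$$

Let $s,s'$ be independent vectors of random signs. By symmetrization and Hoeffding's inequality, the expected maximum absolute value of the first term is at most

$$\frac2n\,\mathbb E\max_{j,l}\Big|\sum_is_iX_{ij}(\Phi m_l')_i\Big|\le\frac{C\sqrt{\log p}}n\,\mathbb E\max_l\|\Phi m_l'\|_2.$$

The second term is bounded in the same way.

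For the third term, symmetrize in $X$ given $Z$, and then in $Z$. Its expected maximum is at most

$$\frac4{n^2}\,\mathbb E\max_{j,l}|s^\top G^{jl}s'|,\qquad G^{jl}=\operatorname{diag}(X_{\cdot j})\,G\operatorname{diag}(Z_{\cdot l}).$$

Bounded genotypes give $\|G^{jl}\|_F\le\|G\|_F$ and $\|G^{jl}\|_2\le\|G\|_2$. Conditionally on the designs, the Hanson–Wright inequality (Rudelson and Vershynin, 2013) gives

$$\mathbb P\{|s^\top G^{jl}s'|>C(\|G\|_F\sqrt v+\|G\|_2v)\}\le2e^{-v},\qquad v>0.$$

After a union bound, the conditional expectation of the maximum is at most $C(\|G\|_F\sqrt{\log p}+\|G\|_2\log p)$.

Next, $KZ_{\cdot l}=\Phi m_l'/n+\Phi(\widehat m_l'-m_l')/n$. By symmetrization in $Z$, the expected maximum norm of the second summand is at most

$$\frac2{n^2}\,\mathbb E\max_l\|G\operatorname{diag}(Z_{\cdot l})s'\|_2\le\frac{C\sqrt{\log p}}{n^2}\,\mathbb E\|G\|_F.$$

The last step applies Hanson–Wright to the squared norm. The term $K^\top X_{\cdot j}$ is symmetric, and $\|K\|_F=\|G\|_F/n^2$. ∎

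We also use the matrix Chernoff bound (Tropp, 2015, Theorem 5.1.1). If $\|\phi(x)\|_2^2\le t$ and $\mathbb E\phi(x)\phi(x)^\top\preceq\mu I$, then for every $\vartheta>0$,

$$\mathbb E\|\Phi\|_2^2\le e^\vartheta n\mu+t\log p/\vartheta. \tag{10}$$

**Proof of (a).** We may assume $\Sigma\ne0$. Fix $\lambda,t>0$, put $\Omega=(\Sigma+\lambda I)^{-1}$, and take

$$\phi(x)=\phi'(x)=\chi(x)\,\Omega^{1/2}x,\qquad\chi(x)=\mathbf 1\{x^\top\Omega x\le t\}.$$

Markov's inequality gives $\mathbb E(1-\chi)\le p_\lambda/t$. The matrix $W=\mathbb E\phi\phi^\top$ satisfies $W\preceq\Omega^{1/2}\Sigma\Omega^{1/2}\preceq I$. With $\Lambda=\mathbb E\|\Phi\|_2^2$, it follows that

$$\mathbb E\|G\|_F^2=n^2\operatorname{tr}W^2\le n^2p_\lambda,\qquad\mathbb E\|G\|_2\le\Lambda.$$

Put $\omega=\lambda+p_\lambda/t$ and

$$v_l=\Omega^{-1/2}e_l-m_l=\lambda\Omega^{1/2}e_l+\mathbb E\{(1-\chi)\,x_l\,\Omega^{1/2}x\}.$$

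The first summand has norm at most $\sqrt\lambda$. Testing the second against a unit vector and applying Cauchy–Schwarz bounds its norm by $\sqrt{p_\lambda/t}$. Thus $\|v_l\|_2^2\le2\omega$. Since $\langle\phi(x),m_l\rangle=\chi(x)x_l-\langle\phi(x),v_l\rangle$,

$$\max_l\|\Phi m_l\|_2\le\sqrt n+\sqrt{2\omega}\,\|\Phi\|_2.$$

Expanding $\langle v_j,v_l\rangle$ gives

$$H_{jl}-\Sigma_{jl}=\langle v_j,v_l\rangle-\lambda\mathbf 1\{j=l\}-2\,\mathbb E\{(1-\chi)x_jx_l\},$$

so $\|H-\Sigma\|_{\max}\le4\omega$.

Now apply Lemma 1 and use $2\sqrt{\omega\Lambda\log p}/n\le\omega+\Lambda\log p/n^2$. This yields

$$\mathbb E\,\mathcal E(G/n^2;\Sigma)\le C\left(\lambda+\frac{p_\lambda}t+\sqrt{\frac{\log p}n}+\frac{\sqrt{p_\lambda\log p}}n+\frac{\Lambda\log p}{n^2}\right). \tag{11}$$

For the first bound in (a), take $\lambda=1/n$, $t=n\sqrt{p/\log p}$ and $\vartheta=\frac14\log p$. Then (10) gives $\Lambda\le np^{1/4}+4t\le5t$. Substituting in (11) and using $p_\lambda\le p$ proves the bound.

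For the second, take $t=n\sqrt{p_\lambda}/\log p$ and $\vartheta=1$. Then $\Lambda\le en+n\sqrt{p_\lambda}$. Substitute in (11) and use $\log p\le n$.

**Proof of (b).** Take $\phi(x)=\Sigma^{-1}x$ and $\phi'(z)=\Gamma^{-1}z$. Then $m_j=m_j'=e_j$ and $H=I$. Also $\|\phi\|_2^2\le M_1^2p$ and $\mathbb E\phi\phi^\top\preceq M_1I$, and the same holds for $\phi'$.

Let constants now depend on $M_1$ and $\nu$. Taking $\vartheta=\log(p/n)$ in (10) shows that $\mathbb E\|\Phi\|_2^2$, $\mathbb E\|\Phi'\|_2^2$ and $\mathbb E\|G\|_2$ are at most $Cp$. Moreover,

$$\mathbb E\|G\|_F^2=n^2\operatorname{tr}(\Sigma^{-1}\Gamma^{-1})\le M_1^2n^2p.$$

Lemma 1 gives $\mathbb E\Delta^*\le C(\sqrt{p\log p}/n+p\log p/n^2)$. Since $\Delta^*\le\Delta(0)\le1$, the second term can be dropped. ∎

### 4.3 Proof of Theorem 3

Let $h(Y)$ have root mean squared error at most $r<\infty$ under every Gaussian member. By Jensen's inequality we may assume that $h$ is not randomized. We show that $\Delta^*\le(4+\sqrt3)r$.

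**Step 1: a saddle function.** For $\pi=(S^\circ,S^+,S^-,\Psi^+,\Psi^-)\in\mathcal S^3\times\mathcal N^2$, define

$$L(A,\pi)=\langle D^\top AD-T,S^+-S^-\rangle+\langle A,\Psi^+-\Psi^-\rangle+\{\operatorname{tr}(ADS^\circ D^\top A)\}^{1/2}+\|A\|_F.$$

If $b,b'$ lie in the unit ball, so do $b_\pm=(b\pm b')/2$. For symmetric $E$,

$$b^\top Eb'=\langle E,b_+b_+^\top-b_-b_-^\top\rangle.$$

We may also take $S^\circ$ of the form $bb^\top$, and take either of $\Psi^\pm$ equal to $I$. These choices are independent of one another, so $\Delta(A)\le\max_\pi L(A,\pi)$.

The function $L$ is continuous, convex in $A$ and concave in $\pi$, and $\pi$ ranges over a compact convex set. The minimax theorem (Sion, 1958) gives

$$\Delta^*\le\inf_A\max_\pi L(A,\pi)=\max_\pi\inf_AL(A,\pi).$$

It therefore suffices to find, for each fixed $\pi$, a matrix $\bar A$ with $L(\bar A,\pi)\le(4+\sqrt3)r$.

**Step 2: a quadratic form extracted from $h$.** For $0\le t\le1$, let

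$$S_t=\tfrac12\{S^\circ+tS^++(1-t)S^-\}\in\mathcal S,\qquad\Psi_t=\tfrac12\{I+t\Psi^++(1-t)\Psi^-\}\in\mathcal N.$$

Write $\mathbb E_t$ for expectation under the corresponding Gaussian member. Under it, $Y\sim N(0,V_t)$ with $V_t=DS_tD^\top+\Psi_t\succeq I/2$. Since $\mathbb E_t(h-\tau)^2\le r^2$, the moments $\mathbb E_th^2$ are bounded uniformly in $t$. Define

$$A_t=\tfrac12\,\mathbb E_t\big[h(Y)\,(V_t^{-1}YY^\top V_t^{-1}-V_t^{-1})\big],\qquad\bar A=\int_0^1A_t\,dt.$$

**Step 3: the first two terms of $L$.** The derivative in $t$ of the log density of $Y$ is

$$\tfrac12\langle V_t^{-1}YY^\top V_t^{-1}-V_t^{-1},\ V_1-V_0\rangle.$$

Its second moment is uniformly bounded. Cauchy–Schwarz therefore justifies Fubini's theorem, which gives $\mathbb E_1h-\mathbb E_0h=\langle\bar A,V_1-V_0\rangle$. Also $\mathbb E_t\tau=\langle T,S_t\rangle$ and $|\mathbb E_t(h-\tau)|\le r$. Hence

$$\langle D^\top\bar AD-T,S^+-S^-\rangle+\langle\bar A,\Psi^+-\Psi^-\rangle=2\{\mathbb E_1(h-\tau)-\mathbb E_0(h-\tau)\}\le4r. \tag{12}$$

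**Step 4: the last two terms of $L$.** Fix $t$. Let $g=(g_1,g_2)$ be standard normal, and write

$$\theta=S_t^{1/2}g_1,\qquad\varepsilon=\Psi_t^{1/2}g_2,\qquad Y=Ug,\quad U=(DS_t^{1/2},\ \Psi_t^{1/2}).$$

Given $Y$, the vector $g$ has mean $U^\top V_t^{-1}Y$ and covariance $I-U^\top V_t^{-1}U$. Conditioning on $Y$ gives

$$\tfrac12\,\mathbb E[h(Y)(gg^\top-I)]=U^\top A_tU.$$

For symmetric $B$, we also have $\frac12\mathbb E[(g^\top Bg)(gg^\top-I)]=B$. The second Hermite coefficient of the estimation error is therefore

$$M:=\tfrac12\,\mathbb E[(h-\tau)(gg^\top-I)]=\begin{pmatrix}S_t^{1/2}(D^\top A_tD-T)S_t^{1/2}&S_t^{1/2}D^\top A_t\Psi_t^{1/2}\\\Psi_t^{1/2}A_tDS_t^{1/2}&\Psi_t^{1/2}A_t\Psi_t^{1/2}\end{pmatrix}.$$

By Cauchy–Schwarz,

$$2\|M\|_F^2=\mathbb E[(h-\tau)(g^\top Mg-\operatorname{tr}M)]\le\sqrt2\,r\|M\|_F,$$

so $\|M\|_F^2\le r^2/2$. Discard the upper left block of $M$, and use $S_t\succeq S^\circ/2$ and $\Psi_t\succeq I/2$ in the other three. This gives

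$$\tfrac12\operatorname{tr}(A_tDS^\circ D^\top A_t)+\tfrac14\|A_t\|_F^2\le r^2/2.$$

Another application of Cauchy–Schwarz yields

$$\{\operatorname{tr}(A_tDS^\circ D^\top A_t)\}^{1/2}+\|A_t\|_F\le\sqrt3\,r. \tag{13}$$

The left side of (13) is a norm of $A_t$, and this norm does not depend on $t$. Thus (13) also holds for $\bar A$. Adding (12) gives $L(\bar A,\pi)\le(4+\sqrt3)r\le6r$. The upper bound on $\mathcal R$ is Theorem 1. ∎

### 4.4 Proof of Theorem 4

With Gaussian noise, $\widehat\tau$ has the same risk at $\theta=b$ and $\theta=-b$. Their equal mixture belongs to $\mathcal P$, so Theorem 1 gives the upper bound.

For the lower bound, assume $\Delta^*>0$. Let $h$ have root mean squared error at most $r$ for every fixed $\|\theta\|\le1$ and every $\Psi\in\mathcal N$. A Gaussian prior puts mass outside the unit ball, where $h$ is uncontrolled. We handle this by clipping $h$ around $\widehat\tau$.

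Fix $0<s\le1$ and $a=108/s$. Let $\widetilde h$ and $\widetilde\tau$ be the projections of $h$ and $\tau$ onto the interval $[\widehat\tau-a\Delta^*,\ \widehat\tau+a\Delta^*]$. Then

$$|\widetilde h-\widetilde\tau|\le\min\{|h-\tau|,\ 2a\Delta^*\},\qquad|\widetilde\tau-\tau|=(|\widehat\tau-\tau|-a\Delta^*)_+\le\frac{(\widehat\tau-\tau)^2}{4a\Delta^*}. \tag{14}$$

Consider a Gaussian member with $\theta\sim N(0,sS)$, where $S\in\mathcal S$. The error $\widehat\tau-\tau$ is a Gaussian polynomial of degree at most two. By hypercontractivity (Janson, 1997, Theorem 5.10), its $L_4$ norm is at most three times its $L_2$ norm, and hence at most $6\Delta^*$. By (14), the $L_2$ norm of $\widetilde\tau-\tau$ is at most $9\Delta^*/a=s\Delta^*/12$.

By the definition of $\kappa$, $\mathbb E\|\theta\|^2\le s\kappa^2$. A centered Gaussian vector satisfies

$$\mathbb P(\|\theta\|>1)\le4\exp\{-1/(8\,\mathbb E\|\theta\|^2)\}$$

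(Ledoux and Talagrand, 1991, Section 3.1). Split the first bound in (14) according to whether $\|\theta\|\le1$. The root mean squared error of $\widetilde h$ is then at most

$$r+\frac{432\Delta^*}s\exp\Big(-\frac1{16s\kappa^2}\Big)+\frac{s\Delta^*}{12}. \tag{15}$$

These laws are exactly the Gaussian members for the norm $\|\cdot\|/\sqrt s$. For that norm, the first term of (7) is multiplied by $s$ and the third by $\sqrt s$. The minimum of (7) is thus at least $s\Delta^*$. By Theorem 3, (15) is at least $s\Delta^*/6$.

Take $s=c_0/\{\kappa^2\log(e\kappa)\}$. The exponential in (15) equals $(e\kappa)^{-1/(16c_0)}$. For a sufficiently small absolute constant $c_0$, the middle term of (15) is at most $s\Delta^*/24$ for all $\kappa\ge1$. Hence $r\ge s\Delta^*/24$. ∎

### 4.5 Proof of Theorem 5

**Proof of (a).** Given a symmetric $A$, let $K/2$ be its upper right block. By (8),

$$\omega:=\|X^\top KZ-I\|_{\max}\le2\Delta(A).$$

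By Theorem 3, it suffices to bound $\omega$ below simultaneously for all $K$.

Take disjoint sets $J_1,J_2$ of $q=\lfloor p/2\rfloor$ markers. Let $X_1,X_2,Z_2$ denote the corresponding column submatrices. For $j\in J_1$, define

$$h_j=X_2^\top(X_1X_1^\top)^{-1}X_{\cdot j},\qquad g_j=Z_2h_j.$$

The following statements hold jointly with probability tending to one.

1. All $n$ singular values of $X_1$ and of $X_2$ lie in $[\sqrt q/2,\,2\sqrt q]$, since $q/n\to\infty$ (Vershynin, 2012, Theorem 5.39). In particular, $h_j$ is well defined and $\|h_j\|_2\le8\sqrt{n/q}$.
2. For all $j\in J_1$, $\|g_j\|_2\le Cn/\sqrt p$ and $\|g_j\|_\infty\le C\sqrt{n\log p/p}$. Indeed, given $X$, the coordinates of $g_j$ are independent and sub-Gaussian with variance proxy $\|h_j\|_2^2$. Apply the Bernstein and Hoeffding inequalities and a union bound.
3. With $\ell=\log(q/n)$, the convex hull of $\{\pm Z_{\cdot l}:l\in J_2\}$ contains $c\,\{v:\|v\|_\infty\le1,\ \|v\|_2\le\sqrt\ell\}$. For random sign vectors and $Cn\le q\le2^n$, this holds with probability at least $1-2e^{-cn}$ (Litvak et al., 2005, Theorem 4.2).

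For large $n$ we have $\ell\log p\le n$. By statements 2 and 3, each $g_j$ is then a linear combination of the columns of $Z_2$ whose coefficients have $\ell_1$ norm at most $Cn/\sqrt{p\ell}$. Since $J_1$ and $J_2$ are disjoint,

$$|X_{\cdot j}^\top Kg_j|\le\frac{Cn\,\omega}{\sqrt{p\ell}}\qquad(j\in J_1).$$

By construction, $\sum_{j\in J_1}X_{\cdot j}g_j^\top=X_2Z_2^\top$. Therefore

$$q(1-\omega)\le\sum_{l\in J_2}X_{\cdot l}^\top KZ_{\cdot l}=\sum_{j\in J_1}X_{\cdot j}^\top Kg_j\le\frac{Cqn\,\omega}{\sqrt{p\ell}}.$$

Thus $\omega\ge c\min\{1,\sqrt{p\ell}/n\}$. Finally, $\ell\ge c(\nu)\log p$ for large $n$.

**Proof of (b).** Put $\rho=\sqrt p/n\le1$. Let the noise be standard normal. Let the pairs $(\beta_j,\gamma_j)$ be i.i.d. centered normal, with variances $1/(4p)$ and correlation $\pm\rho$. Decomposing each pair along $(1,1)$ and $(1,-1)$ gives $\sum_c\|b_c\|_1^2=1$, so both laws belong to the class.

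The conditional covariance matrices $V_\pm$ of $Y$ satisfy $V_\pm\succeq I$. The conditional Kullback–Leibler divergence is at most its symmetrized version,

$$\tfrac12\operatorname{tr}\{V_+^{-1}(V_+-V_-)V_-^{-1}(V_+-V_-)\}\le\tfrac12\|V_+-V_-\|_F^2=\frac{\rho^2}{4p^2}\|XZ^\top\|_F^2.$$

Since $\mathbb E\|XZ^\top\|_F^2=n^2p$, the joint divergence is at most $1/4$. By Pinsker's inequality, the sign of any estimator fails to identify the law with probability at least $0.32$ under one of the two laws.

Under these laws, $\mathrm I$ has mean $\pm\rho/4$ and variance at most $1/(8p)=o(\rho^2)$. It is therefore within $\rho/8$ of its mean with probability tending to one. The claim follows. ∎
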